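\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\Imot}{I^{\mathfrak m}}
\newcommand{\Ia}{I^{\mathfrak a}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\dch}{\mathrm{dch}}

\begin{document}

\title[Rings of multiple zeta values over the integers]
{Structure theorems for rings of multiple zeta values over the integers}
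\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the ring spanned over $\ZZ$ by the motivic multiple zeta values.
It is the tensor product of two rings. One is the integral shuffle algebra on
letters of weights $3,5,7,\dots$. The other has basis $(2\pi i)^n/M(n)$, $n$
even, where $M(n)$ is Minkowski's bound for the orders of the finite subgroups
of $\mathrm{GL}_n(\QQ)$. We prove corresponding theorems at roots of unity and
for the torsion-free ring defined by the double shuffle relations. As a
consequence, the least possible denominators of a rational Drinfeld associator
are exactly the numbers $M(n)$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, rings are commutative with identity and tensor products are taken
over $\ZZ$. The $p$-adic valuation is written $v_p$.

\subsection{Mixable shuffle algebras and multiple zeta values}

The multiple zeta values
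\[
\zeta(k_1,\dots,k_r)=\sum_{0<m_1<\cdots<m_r}m_1^{-k_1}\cdots m_r^{-k_r},
\qquad k_i\geq1,\quad k_r\geq2,
\]
multiply by two mixable shuffle products. As nested sums they obey the product
of weight $1$, and as iterated integrals they obey the product of weight $0$.
Both rules have integer coefficients, so the $\ZZ$-span of these numbers and
$1$ is a ring.

The mixable shuffle algebras themselves are well understood. Over $\QQ$ they
are polynomial algebras, by Radford~\cite{Rad} and Hoffman~\cite{Ho}. Over
$\ZZ$, Hazewinkel~\cite{Ha} proved the Ditters Conjecture that the algebra
governing the nested sums is polynomial. Guo and Xie~\cite{GX} extended this to
other semigroups, passing in turn through the base rings $\QQ$, $\FF_p$,
$\ZZ_p$ and $\ZZ$.

We ask the same question after the relations among multiple zeta values have
been imposed. To separate it from open problems in transcendence, one works
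with motivic multiple zeta values, or with formal ones subject only to the
regularized double shuffle relations. With rational coefficients the answer is
known. Brown~\cite{Br}, building on Deligne and Goncharov~\cite{DG}, identified
the motivic algebra with
\begin{equation}\label{eq:brown}
\QQ[\pi^2]\ot\Sh(f_3,f_5,f_7,\dots),
\end{equation}
where $\Sh$ denotes the shuffle algebra. \'Ecalle and Racinet~\cite{Rac}
showed that the formal algebra is polynomial.

\subsection{Integral structures and denominators of associators}

Recent work treats the $\ZZ$-span as a module. Hirose, Maesaka, Seki and
Watanabe~\cite{HMSW} proved that the values with all $k_i\geq2$ span it.
Hirose~\cite{Hi} proved that the values with all $k_i\in\{2,3\}$ span it once
the odd primes are inverted. The ring is not the obvious integral form
of~\eqref{eq:brown}. For example, $\zeta(1,3)=\zeta(2)^2/10$.

A closely related problem is to find a rational Drinfeld associator with small
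denominators. Alekseev, Podkopaeva and \v Severa~\cite{APS} obtained an
explicit upper bound by studying $p$-adic associators fixed by an element of
the absolute Galois group.

\subsection{The integral ring of multiple zeta values}

Let $\cH$ be the $\ZZ$-span of the motivic multiple zeta values and let $t$ be
the motivic version of $2\pi i$. Put
\begin{equation}\label{eq:mink}
M(n)=\prod_p p^{\,\sum_{i\geq0}\lfloor n/(p^i(p-1))\rfloor}.
\end{equation}
By a theorem of Minkowski, this is the least common multiple of the orders of
the finite subgroups of $\mathrm{GL}_n(\QQ)$; see~\cite{Se}. For $n=2,4,6$ it
equals $24$, $5760$, $2903040$. Our main result (Theorem~\ref{thm:main}) is an
isomorphism of graded rings
\begin{equation}\label{eq:main}
\cH\;\cong\;\Big(\bigoplus_{n\geq0\ \mathrm{even}}\ZZ\,\frac{t^n}{M(n)}\Big)
\ot\Sh(f_3,f_5,f_7,\dots),
\end{equation}
with the shuffle algebra taken over $\ZZ$. No prime is inverted and no
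hypothesis on irregular primes is needed. The same theorem covers multiple zeta
values at the $N$-th roots of unity for every even $N$, and for every odd $N$
up to a power of $2$ in the first factor.

We take the base rings in the same order as~\cite{GX}; see
Table~\ref{tb:sum}. Section~\ref{sec:q} collects what we need over $\QQ$.
Section~\ref{sec:fp} describes Hopf rings with divided powers over $\FF_p$
(Theorem~\ref{thm:fp}). This accounts for the second factor
in~\eqref{eq:main}. Section~\ref{sec:zp} computes the first factor over $\ZZ_p$
(Theorem~\ref{thm:zp}). The upper bound there uses the Galois method
of~\cite{APS}, sharpened at $p=2$ by duality and distribution, and we exhibit
elements that attain it.

In Section~\ref{sec:z} the local results are assembled over $\ZZ$. We then
compute the group of multiple zeta values modulo products, including its
torsion (Corollary~\ref{co:indec}), and prove an integral form of the
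\'Ecalle--Racinet theorem (Theorem~\ref{thm:formal}). Finally we show that the
numbers $M(n)$ are the least possible denominators of a rational associator,
and that a single even associator attains all of them
(Theorem~\ref{thm:ass}).

\begin{table}[ht]
\centering\small
\caption{Structure of mixable shuffle algebras and of their quotients}
\label{tb:sum}
\begin{tabular}{|l|c|l|l|}
\hline
&base ring&object&result\\
\hline\hline
\cite{Rad,Ho}&$\QQ$&mixable shuffles&polynomial\\
\cite{Ha,GX}&$\ZZ$&mixable shuffles of weight $\pm1$&polynomial\\
&&on free abelian semigroups&\\
\cite{Rac}&$\QQ$&formal values&polynomial\\
\cite{Br}&$\QQ$&motivic values&Eq.~\eqref{eq:brown}\\
\cite{Hi}&$\ZZ_{(2)}$&motivic values&module basis\\
\hline
This paper&$\ZZ_p$&multiples of powers of $t$&Theorem~\ref{thm:zp}\\
&$\ZZ$&motivic values of level $N$&Theorem~\ref{thm:main}\\
&$\FF_p$&motivic values&Corollary~\ref{co:modp}\\
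&$\ZZ$&formal values&Theorem~\ref{thm:formal}\\
\hline
\end{tabular}
\end{table}

\section{Structure theorems on $\QQ$}\label{sec:q}

This section fixes notation and states the known results on motivic iterated
integrals that are used later.

\subsection{Shuffle algebras and motivic iterated integrals}

For a set $X$, let $\Sh(X)$ be the free abelian group on the words in $X$, with
the shuffle product. It is the mixable shuffle algebra $\MS_{\ZZ,0}(X)$
of~\cite{GX}.

Fix $N\geq1$, let $\mu_N\subset\CC$ be the group of $N$-th roots of unity, and
put $F=\QQ(\mu_N)$. Let $X_N=\{e_a\mid a\in\{0\}\cup\mu_N\}$, each letter having
weight $1$. A word $w=e_{a_1}\cdots e_{a_n}$ is {\bf convergent} if $a_1\neq0$
and $a_n\neq1$. Then
\[
I(w)=\int_{0<z_1<\cdots<z_n<1}\frac{dz_1}{z_1-a_1}\cdots\frac{dz_n}{z_n-a_n}
\]
converges. For $N=1$ these integrals are the multiple zeta values up to sign.

The category of mixed Tate motives over $F$ has a canonical graded fiber
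functor $\omega$ and a Betti fiber functor $\omega_B$, both over $\QQ$. Write
$\mathrm{Aut}^{\ot}(\omega)=U\rtimes\mathbb G_m$ with $U$ prounipotent. The
graded algebra of motivic periods is
$\cP=\cO(\mathrm{Isom}^{\ot}(\omega,\omega_B))$. It has a period homomorphism to
$\CC$, an element $t$ of weight $1$ with period $2\pi i$, and a graded coaction
$\Delta:\cP\to\cO(U)\ot\cP$. Since $\mathrm{Isom}^{\ot}(\omega,\omega_B)$ is a
torsor,
\begin{equation}\label{eq:inv}
\{\xi\in\cP\mid\Delta\xi=1\ot\xi\}=\QQ[t,t^{-1}].
\end{equation}

Deligne and Goncharov~\cite{DG} construct the motivic torsor of paths on
$\mathbb G_m\setminus\mu_N$ between the standard tangential base points at $0$
and $1$, with its Betti and $p$-adic realizations. Pairing words with the
straight path $\dch$, or with the $U$-orbit of the canonical path, gives graded
ring homomorphisms
\[
\Imot:\Sh(X_N)\to\cP,\qquad \Ia:\Sh(X_N)\to\cO(U).
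\]
Both vanish on $e_0$ and $e_1$, and $\Imot(w)$ has period $I(w)$ for convergent
$w$. An identity for $\Imot$ at level $N$ remains valid at every multiple of
$N$.

\begin{theorem}[\cite{DG,Go,Br,De}]\label{thm:known}
\leavevmode
\begin{enumerate}
\item\label{it:co}
There is a coproduct $\Delta_\circ$ making $\Sh(X_N)$ a connected graded Hopf
algebra over $\ZZ$, dual to Ihara's group law, such that
\[
\Delta\Imot=(\Ia\ot\Imot)\Delta_\circ,\qquad
\Delta\Ia=(\Ia\ot\Ia)\Delta_\circ .
\]
\item\label{it:dual}
Let $w$ be a convergent word of weight $n$ in $e_0,e_1$. Let $w^\dagger$ be
obtained by reversing $w$ and exchanging the two letters, and let $w^\sharp$ be
obtained by substituting $2e_0$ for $e_0$ and $e_1+e_{-1}$ for $e_1$. Then the
duality and distribution relations hold:
\[
\Imot(w)=(-1)^n\Imot(w^\dagger)=\Imot(w^\sharp).
\]
\item\label{it:euler}
For $m\geq1$ we have $\Imot((e_1e_0)^m)=t^{2m}/(4^m(2m+1)!)$.
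\item\label{it:free}
The $\QQ$-span of the image of $\Ia$ is isomorphic, as a graded algebra, to
$\QQ\ot\Sh(f_3,f_5,\dots)$ if $N=1$ and to $\QQ\ot\Sh(f_1,f_3,f_5,\dots)$ if
$N=2$. Here $f_j$ has weight $j$.
\end{enumerate}
\end{theorem}

\subsection{The integral forms}

\begin{defn}
We define the graded rings
\[
\cH^N=\Imot(\Sh(X_N)),\qquad \cA^N=\Ia(\Sh(X_N)),\qquad
\cB^N=\cH^N\cap\QQ[t].
\]
The superscript is omitted when $N=1$.
\end{defn}

Each homogeneous component is a finitely generated subgroup of a $\QQ$-vector
space, hence free of finite rank. The formulas for shuffle regularization have
integer coefficients~\cite{IKZ}, so $\cH^N$ is spanned by $1$ and the images of
convergent words. Thus $\cH$ is the ring of the introduction. By
Theorem~\ref{thm:known}.(\ref{it:co}), $\cA^N$ is a Hopf algebra over $\ZZ$ and
coacts on $\cH^N$. By Eq.~\eqref{eq:inv} the ring of coinvariants is $\cB^N$.

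\begin{lemma}\label{lem:elements}
The ring $\cB^N$ contains
\begin{enumerate}
\item\label{it:e1} $t^2/24$, and $t^{p-1}/(2^{p-1}p!)$ for each odd prime $p$;
\item\label{it:e2} $t^2/48$, if $N$ is even;
\item\label{it:e3} $t/N$ and $t/2$, if $N\geq3$.
\end{enumerate}
If $N\leq2$, then $\cB^N_n=0$ for odd $n$.
\end{lemma}

\begin{proof}
For (\ref{it:e1}), take $m=1$ and $m=(p-1)/2$ in
Theorem~\ref{thm:known}.(\ref{it:euler}). For (\ref{it:e2}), the distribution
relation for $e_1e_0$ gives $\Imot(e_{-1}e_0)=-t^2/48$.

For (\ref{it:e3}), let $\eta=e^{2\pi ik/N}$ with $0<k<N$. The element
$\Ia(e_\eta)$ is the class of $1-\eta^{-1}$ in $\cO(U)_1=F^\times\ot\QQ$. Since
$1-\eta$ and $1-\eta^{-1}$ differ by a root of unity,
$\Imot(e_\eta-e_{\eta^{-1}})$ is coinvariant. So it is a rational multiple of
$t$. Its period is $\log(1-\eta^{-1})-\log(1-\eta)=2\pi i\,(1/2-k/N)$. The cases
$k=1$ and $k=2$ now give $t/N$ and $t/2$.

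If $N\leq2$, the periods of all elements of $\cH^N$ are real. This proves the
last assertion.
\end{proof}

\section{Structure theorems on $\FF_p$}\label{sec:fp}

Over $\FF_p$ the shuffle algebra is a tensor product of truncated polynomial
algebras~\cite[Theorem~3.7]{GX}. We show here that $\cA^N$ has the same
property. The reason is that both rings carry divided powers and a coproduct.

\subsection{Notations and preparations}

For a graded ring $A=\bigoplus_{n\geq0}A_n$ with $A_0=\ZZ$, let $A_+$ be the
ideal of elements of positive weight and let $\varepsilon:A\to\ZZ$ be the
projection. In a $\QQ$-algebra write $a^{[m]}=a^m/m!$. A {\bf divided monomial}
in $x_1,x_2,\dots$ is a finite product $x_1^{[m_1]}x_2^{[m_2]}\cdots$.

\begin{defn}
A {\bf divided power ring} is a graded ring $A$ with $A_0=\ZZ$ such that every
$A_n$ is free of finite rank and $a^{[m]}\in A$ for all $a\in A_+$ and
$m\geq0$. It is a {\bf divided power Hopf ring} if it is also a graded Hopf
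algebra over $\ZZ$. We write $A=\Gamma[x_1,x_2,\dots]$, and call $A$ {\bf free},
if the divided monomials in homogeneous elements $x_i\in A_+$ form a
$\ZZ$-basis of $A$.
\end{defn}

We have
\begin{equation}\label{eq:pd}
(a+b)^{[m]}=\sum_{j}a^{[j]}b^{[m-j]},\quad (ab)^{[m]}=a^mb^{[m]},\quad
(a^{[l]})^{[m]}=\frac{(lm)!}{m!\,l!^m}\,a^{[lm]},
\end{equation}
and the last coefficient is an integer for $l\geq1$. Hence the $\ZZ$-span of the
divided monomials in any homogeneous elements of $A_+$ is a subring, and its
part of positive weight is closed under divided powers.

\begin{lemma}\label{lem:pd}
Let $X$ be a positively graded set with finitely many elements of each weight.
Then $\Sh(X)$ is a divided power ring, and so is every nonzero torsion-free
graded quotient of it. In particular $\cH^N$, $\cA^N$ and $\cB^N$ are divided
power rings.
\end{lemma}

\begin{proof}
The symmetric group of degree $m$ acts freely on the set of shuffles of $m$
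labeled copies of a nonempty word $w$, without changing the resulting word. So
$w^{[m]}\in\Sh(X)$. Eq.~\eqref{eq:pd} extends this to all of $\Sh(X)_+$. The
property passes to torsion-free quotients, and from $\cH^N$ to its intersection
with $\QQ[t]$.
\end{proof}

\subsection{Divided power Hopf rings with coefficients in $\FF_p$}

For a divided power ring $A$, let $J\subseteq A_+$ be the subgroup generated by
all $ab$ and $a^{[m]}$, where $a,b\in A_+$ are homogeneous and $m\geq2$. The
next result is a case of the structure theorem of Andr\'e~\cite{An} and
Sj\"odin~\cite{Sj}. We give a direct proof, because its derivations are needed
again in Section~\ref{sec:z}.

\begin{theorem}\label{thm:fp}
Let $A$ be a divided power Hopf ring and $p$ a prime. Let $x_1,x_2,\dots$ be
homogeneous elements of nondecreasing weights whose classes form a basis of
$(A_+/J)\ot\FF_p$. Then the divided monomials in the $x_i$ form a basis of
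$A\ot\FF_p$.
\end{theorem}

\begin{proof}
Let $A'$ be the $\ZZ$-span of the divided monomials. We prove $A_n=A'_n+pA_n$ by
induction on $n$. By the choice of the $x_i$, it is enough to consider the
generators $ab$ and $a^{[m]}$ of $J_n$. The induction hypothesis applies to $a$
and $b$, which settles $ab$. Writing $a=a'+pa''$ with $a'\in A'$, we get
$a^{[m]}\equiv a'^{[m]}$ modulo $pA$ from Eq.~\eqref{eq:pd}, and
$a'^{[m]}\in A'$.

For linear independence, let $\lambda_i:A\to\FF_p$ be the additive map that
vanishes on $A_0+J$ and satisfies $\lambda_i(x_j)=\delta_{ij}$. Then
$\lambda_i(ab)=\lambda_i(a)\varepsilon(b)+\varepsilon(a)\lambda_i(b)$, so
\[
\partial_i=(\lambda_i\ot\id)\Delta
\]
is a derivation of $A\ot\FF_p$. For homogeneous $a\in A_+$, write
$\Delta a=1\ot a+c$ with $c\in A_+\ot A$. Then
$\Delta(a^{[m]})=\sum_j c^{[j]}(1\ot a^{[m-j]})$, and Eq.~\eqref{eq:pd} shows
that $c^{[j]}\in J\ot A$ for $j\geq2$. Therefore
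\[
\partial_i(a^{[m]})=a^{[m-1]}\,\partial_ia .
\]
The map $\partial_i$ lowers weights by the weight of $x_i$, so
$\partial_ix_j=\delta_{ij}$ for $j\leq i$.

Suppose the divided monomials in $x_1,\dots,x_{i-1}$ are independent modulo $p$.
Consider a relation $\sum_{j=0}^m g_jx_i^{[j]}=0$, where each $g_j$ is an
$\FF_p$-combination of those monomials. Applying $\partial_i^m$ gives $g_m=0$.
Repeating this, all $g_j$ vanish. The theorem follows by induction on $i$.
\end{proof}

\section{Structure theorems on $\ZZ_p$}\label{sec:zp}

We now find which rational multiples of $t^n$ are integer combinations of
motivic iterated integrals, one prime at a time. If $p^a$ is the exact power of
$p$ dividing $N$, define a positive integer $M_N(n)$ by
\begin{equation}\label{eq:MN}
v_p(M_N(n))=
\begin{cases}
\sum_{i\geq0}\lfloor n/(p^i(p-1))\rfloor,&p^a=1,\\[2pt]
n+\lfloor n/2\rfloor+v_2(n!),&p^a=2,\\[2pt]
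an+v_p(n!),&p^a>2.
\end{cases}
\end{equation}
Thus $M_1(n)=M(n)$. The first line equals $m+v_p(m!)$, where
$m=\lfloor n/(p-1)\rfloor$.

\subsection{An upper bound from the Galois action}

The idea of bounding denominators by diagonalizing a Galois element is taken
from~\cite{APS}.

\begin{prop}\label{pp:galois}
Let $q\in\QQ$ and suppose that $qt^n\in\cH^N$. Let $p^a$ be the exact power of
$p$ dividing $N$. If $c>1$ is an integer prime to $p$ with
$c\equiv1\pmod{p^a}$, then
\[
q\,(c-1)(c^2-1)\cdots(c^n-1)\in\ZZ_p .
\]
\end{prop}

\begin{proof}
By the congruence on $c$, there is $\sigma\in\mathrm{Gal}(\overline F/F)$ on
which the $p$-adic cyclotomic character takes the value $c$. For a mixed Tate
motive $V$ over $F$, identify $\omega_B(V)\ot\QQ_p$ with the $p$-adic
realization. Then $\sigma$ acts on it, preserves the weight filtration, and acts
on $\mathrm{gr}^W_{-2j}$ by $c^j$. These eigenvalues are distinct. So the
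eigenspaces of $\sigma$ split the filtration, compatibly with morphisms and
tensor products. Together with the Betti generator of $\QQ(1)$, this gives an
isomorphism of fiber functors $\omega\ot\QQ_p\cong\omega_B\ot\QQ_p$. It defines
a ring homomorphism
\[
\mathrm{ev}:\cP\to\QQ_p,\qquad \mathrm{ev}(t)=1 .
\]

Let $\Pi$ be the set of homotopy classes of paths on $\CC^\times\setminus\mu_N$
between the two tangential base points. Filter $\ZZ_p[\Pi]$ by the powers
$\mathcal I^j$ of the augmentation ideal of the fundamental group, and put
$\Lambda=\ZZ_p[\Pi]/\mathcal I^{n+1}$, with induced filtration $\Lambda^j$. Then
$\Lambda\ot\QQ$ is the $p$-adic realization of the motive dual to the iterated
integrals of length at most $n$, and $\Lambda^j\ot\QQ=W_{-2j}$. The lattice
$\Lambda$ is stable under $\sigma$, since $\sigma$ acts on the pro-$p$
completion of $\Pi$. On $\Lambda^j/\Lambda^{j+1}$ it acts by $c^j$.

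The fundamental group is free on loops $\gamma_b$ around the points
$b\in\{0\}\cup\mu_N$. So $\Lambda^n$ has the basis
$(\gamma_{b_1}-1)\cdots(\gamma_{b_n}-1)\,\dch$. Under the isomorphism of fiber
functors, this basis is dual to the words of length $n$. Hence the numbers
$\mathrm{ev}(\Imot(w))$, for $w$ of length $n$, are the coordinates in this
basis of the component of $\dch$ with eigenvalue $c^n$. That component is
\[
\prod_{j=0}^{n-1}\frac{\sigma-c^j}{c^n-c^j}\ \dch .
\]
The operator $\sigma-c^j$ maps $\Lambda^j$ into $\Lambda^{j+1}$, so the product
of the numerators maps $\dch$ into $\Lambda^n$. The product of the denominators
is $\prod_{j=1}^n(c^j-1)$ times a unit. Thus
$\prod_{j=1}^n(c^j-1)\cdot\mathrm{ev}(\cH^N_n)\subseteq\ZZ_p$. Since
$\mathrm{ev}(qt^n)=q$, we are done.
\end{proof}

For $N=1$ and $p=2$ this bound is too large by a factor $2^{n/2}$. We recover
that factor by passing to level $2$.

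\begin{lemma}\label{lem:two}
We have $\cH^1_{2m}\subseteq2^m\,\cH^2_{2m}$, and hence
$\cB^1_{2m}\subseteq2^m\,\cB^2_{2m}$.
\end{lemma}

\begin{proof}
Let $w$ be a convergent word of length $2m$ in $e_0,e_1$. One of $w$ and
$w^\dagger$ has at least $m$ letters $e_0$. By duality we may assume that $w$
does. Then $w^\sharp\in2^m\Sh(X_2)$, and $\Imot(w)=\Imot(w^\sharp)$.
\end{proof}

\subsection{Powers of $2\pi i$ with coefficients in $\ZZ_p$}

\begin{theorem}\label{thm:zp}
Let $n\geq1$, with $n$ even if $N\leq2$. Let $p$ be a prime, with $p\neq2$ if
$N$ is odd and $N\geq3$. Then
\[
\cB^N_n\ot\ZZ_p=\ZZ_p\,\frac{t^n}{M_N(n)} .
\]
\end{theorem}

\begin{proof}
In each case we prove $\subseteq$ by choosing $c$ in
Proposition~\ref{pp:galois}. We prove $\supseteq$ by taking products and divided
powers of the elements in Lemma~\ref{lem:elements}, which Lemma~\ref{lem:pd}
allows.

\smallskip\noindent
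{\em Case 1: $p$ is odd and $p\nmid N$.} Write $n=m(p-1)+r$ with $0\leq r<p-1$.
Let $c$ be a primitive root modulo $p^2$. Then $v_p(c^j-1)=1+v_p(i)$ if
$j=(p-1)i$, and $v_p(c^j-1)=0$ if $p-1$ does not divide $j$. The sum over
$j\leq n$ is $m+v_p(m!)$, which proves $\subseteq$. Conversely,
$(t^{p-1}/p)^{[m]}\in\cB^N\ot\ZZ_p$. Also $t^r\in\cB^N$, because $t\in\cB^N$ if
$N\geq3$, while $r$ is even and $t^2\in\cB^N$ if $N\leq2$. The product of these
two elements is $t^n/(p^mm!)$.

\smallskip\noindent
{\em Case 2: $p^a>2$.} Take $c=1+p^a$. Then $v_p(c^j-1)=a+v_p(j)$, and the sum
over $j\leq n$ is $an+v_p(n!)$. The element $(t/N)^{[n]}$ attains this bound.

\smallskip\noindent
{\em Case 3: $p^a=2$.} Put $m=\lfloor n/2\rfloor$ and take $c=3$. Then
$v_2(c^j-1)$ is $1$ for odd $j$ and $3+v_2(i)$ for $j=2i$. The sum over $j\leq n$
is
\[
n+2m+v_2(m!)=n+m+v_2(n!).
\]
This bound is attained by $(t^2/48)^{[m]}$ if $n$ is even, and by
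$(t/2)(t^2/48)^{[m]}$ if $n$ is odd. In the latter case $N\geq3$ by hypothesis.

\smallskip\noindent
{\em Case 4: $p=2$ and $N=1$.} Write $n=2m$. By Case~3 and Lemma~\ref{lem:two},
$qt^n\in\cB$ implies
\[
-v_2(q)\leq n+m+v_2(n!)-m=v_2(M(n)).
\]
Since $n+v_2(n!)=3m+v_2(m!)$, the element $(t^2/24)^{[m]}$ attains this bound.
\end{proof}

\begin{coro}\label{co:zp}
Put $u=t^2/24$. If $p\leq3$, then $\cB\ot\ZZ_p=\Gamma[u]\ot\ZZ_p$. If $p\geq5$,
put $z=u^{(p-1)/2}/p$. Then $\cB\ot\ZZ_p$ has the $\ZZ_p$-basis
\[
u^rz^{[m]},\qquad 0\leq r<(p-1)/2,\quad m\geq0 .
\]
\end{coro}

\begin{proof}
In each even weight $n$ exactly one basis element is proposed, and it is a
$p$-adic unit times $t^n/M(n)$.
\end{proof}

\section{Structure theorems on $\ZZ$}\label{sec:z}

We first prove two general statements on divided power rings. We then apply them
to motivic multiple zeta values, to the double shuffle relations and to
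associators.

\subsection{Divided power rings with coefficients in $\ZZ$}

The first statement is a divided power counterpart of the local-global principle
of Hazewinkel and Guo--Xie~\cite[Theorem~5.2]{GX}.

\begin{theorem}\label{thm:free}
Every divided power Hopf ring $A$ is free. As a graded ring it is determined up
to isomorphism by the ranks of the $A_n$.
\end{theorem}

\begin{proof}
Let $l_n(p)$ be the dimension of $(A_n/J_n)\ot\FF_p$ for $n\geq1$. By
Theorem~\ref{thm:fp},
\[
\sum_{n\geq0}\operatorname{rank}(A_n)\,s^n=\prod_{n\geq1}(1-s^n)^{-l_n(p)} .
\]
So $l_n(p)$ is determined by the ranks and does not depend on $p$. The finitely
generated group $A_n/J_n$ is therefore free. Lift a $\ZZ$-basis of each
$A_n/J_n$ to $A_n$, and list the lifts as $x_1,x_2,\dots$ by nondecreasing
weight. By Theorem~\ref{thm:fp}, the divided monomials of weight $n$ form a
basis of $A_n\ot\FF_p$ for every $p$. Hence they form a basis of $A_n$.
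\end{proof}

The next proof combines this freeness with the filtration argument of Milnor and
Moore~\cite[Section~4]{MM}.

\begin{theorem}\label{thm:split}
Let $A=\Gamma[x_1,x_2,\dots]$ be a divided power Hopf ring and let $H$ be a
divided power ring. Let $\Delta:H\to A\ot H$ be a coaction which is a graded
ring homomorphism, and put $B=\{b\in H\mid\Delta b=1\ot b\}$. Suppose that
$\rho=(\id\ot\varepsilon)\Delta:H\to A$ is surjective. Then, for any homogeneous
$y_i\in H$ with $\rho(y_i)=x_i$, multiplication gives an isomorphism
\[
B\ot\Gamma[y_1,y_2,\dots]\cong H .
\]
\end{theorem}

\begin{proof}
Since $A$ is free, there is a graded ring homomorphism $s:A\to H$ with
$s(x_i^{[m]})=y_i^{[m]}$, and $\rho s=\id$. For $a\in A_e$, the component of
$\Delta s(a)$ in $A_e\ot H$ is $\rho s(a)\ot1$. So for $b\in B$ we have
\begin{equation}\label{eq:lead}
\Delta(s(a)b)\in a\ot b+\sum_{j<e}A_j\ot H .
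\end{equation}
Since each $A_e$ is free, $A_e\ot B$ embeds in $A_e\ot H$. Looking at the
largest $e$ that occurs, we see from Eq.~\eqref{eq:lead} that the ring
homomorphism $a\ot b\mapsto s(a)b$ is injective.

For surjectivity, let $0\neq h\in H$. Then $\Delta h\neq0$. Let $e$ be the
largest integer for which $\Delta h$ has a nonzero component in $A_e\ot H$.
Write this component as $\sum_ka_k\ot h_k$, where the $a_k$ form a basis of
$A_e$. For $j>0$, the element $(\Delta\ot\id)\Delta h$ has no component in
$A_e\ot A_j\ot H$. By coassociativity the same holds for
$(\id\ot\Delta)\Delta h$. Thus no $\Delta h_k$ has a component in $A_j\ot H$
with $j>0$, which means that $h_k\in B$. By Eq.~\eqref{eq:lead}, the element
$h-\sum_ks(a_k)h_k$ is either zero or has a smaller value of $e$. We conclude by
induction on $e$.
\end{proof}

\subsection{Multiple zeta values with coefficients in $\ZZ$}

\begin{theorem}\label{thm:main}
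Let $N\geq1$.
\begin{enumerate}
\item\label{it:m1}
The ring $\cA^N$ is a free divided power ring, and there are homogeneous
elements $y_i\in\cH^N$ such that
\[
\cH^N=\cB^N\ot\Gamma[y_1,y_2,\dots]\cong\cB^N\ot\cA^N .
\]
\item\label{it:m2}
If $N=1$ or $N$ is even, then
\[
\cB^N=\bigoplus_n\ZZ\,\frac{t^n}{M_N(n)},
\]
where $n$ runs over the even integers $n\geq0$ if $N\leq2$, and over all
$n\geq0$ otherwise. For odd $N\geq3$ the equality holds after inverting $2$.
\item\label{it:m3}
There are isomorphisms of graded rings
\[
\cH\cong\cB\ot\Sh(f_3,f_5,f_7,\dots),\qquad
\cH^2\cong\cB^2\ot\Sh(f_1,f_3,f_5,\dots).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(\ref{it:m1}). By Lemma~\ref{lem:pd} and Theorem~\ref{thm:free}, $\cA^N$ is
free. Theorem~\ref{thm:known}.(\ref{it:co}) gives $\rho(\Imot(w))=\Ia(w)$, so
$\rho:\cH^N\to\cA^N$ is surjective. Now apply Theorem~\ref{thm:split}.

(\ref{it:m2}). A lattice in $\QQ t^n$ is determined by its $p$-adic completions.
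So this follows from Theorem~\ref{thm:zp} and the last assertion of
Lemma~\ref{lem:elements}.

(\ref{it:m3}). With the deconcatenation coproduct, the two shuffle algebras are
divided power Hopf rings. By Theorem~\ref{thm:known}.(\ref{it:free}) they have
the same ranks as $\cA$ and $\cA^2$, respectively. So they are isomorphic to
these rings by Theorem~\ref{thm:free}.
\end{proof}

We record three consequences. Let $\ell_n$ be the number of Lyndon words of
weight $n$ in $f_3,f_5,\dots$, with $\ell_n=0$ when $n$ is not an integer. By
Radford's theorem, $\ell_n$ is the number of the $y_i$ of weight $n$ when $N=1$.

\begin{coro}\label{co:modp}
If $p\geq5$, then
\[
\cH\ot\FF_p\cong\FF_p[u]/\langle u^{(p-1)/2}\rangle\ot
\bigotimes_{y\in Y}\ \bigotimes_{i\geq0}\
\FF_p[y^{[p^i]}]/\langle(y^{[p^i]})^p\rangle ,
\]
where $Y=\{z,y_1,y_2,\dots\}$. If $p\leq3$, the same holds with the first factor
omitted and with $u$ in place of $z$.
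\end{coro}

\begin{proof}
Combine Theorem~\ref{thm:main} with Corollary~\ref{co:zp}. The ring $\Gamma[y]$
is the shuffle algebra on one letter, so its reduction modulo $p$ is the
displayed product over $i$~\cite[Theorem~3.7]{GX}.
\end{proof}

\begin{coro}\label{co:indec}
For $n>2$, the weight $n$ part of $\cH_+/(\cH_+\cdot\cH_+)$ is isomorphic to
\[
\ZZ^{\ell_n}\oplus\bigoplus_p(\ZZ/p)^{\epsilon_p(n)+\sum_{i\geq1}\ell_{n/p^i}},
\]
where $\epsilon_p(n)=1$ if $n=p^i(p-1)$ for some $i\geq0$, and $\epsilon_p(n)=0$
otherwise.
\end{coro}

\begin{proof}
The group of indecomposables of a tensor product is the direct sum of those of
the factors. In $\Gamma[y]$, the class of $y^{[m]}$ for $m\geq2$ has order
$\gcd_{0<j<m}\binom mj$. This is $p$ if $m$ is a power of a prime $p$, and $1$
otherwise. That accounts for the $y_i$, and for $\cB\ot\ZZ_p$ when $p\leq3$.

Let $p\geq5$. In weight $n>2$, the element $u^rz^{[m]}$ of Corollary~\ref{co:zp}
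is a product unless $r=0$. The products of two basis elements of positive weight
that have the weight of $z^{[m]}$ are $\binom mjz^{[m]}$ for $0<j<m$, and
$pm\binom{m-1}jz^{[m]}$ for $0\leq j<m$. So over $\ZZ_p$ the class of $z^{[m]}$
has order $p$ if $m=p^i$ with $i\geq0$, and is zero otherwise.
\end{proof}

For $n=4$ the group is $\ZZ/10$, in agreement with
$\zeta(1,3)=\zeta(2)^2/10=(2\pi)^4/5760$.

The third consequence is a test for integrality. Write
$\cA^N=\Gamma[x_1,x_2,\dots]$ as in Theorem~\ref{thm:free}, and let
$\lambda_i:\cA^N\to\ZZ$ take the coefficient of $x_i$. Then
$\partial_i=(\lambda_i\ot\id)\Delta$ is a derivation of $\cH^N$ that vanishes on
$\cB^N$. Let $\kappa:\cH^N\to\cB^N$ be the $\cB^N$-algebra homomorphism that
kills all $y_i^{[m]}$ with $m\geq1$. Extend these maps $\QQ$-linearly.

\begin{coro}\label{co:test}
An element $\xi\in\cH^N\ot\QQ$ lies in $\cH^N$ if and only if
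$\kappa(\partial_{i_1}\cdots\partial_{i_k}\xi)\in\cB^N$ for all $k\geq0$ and all
$i_1,\dots,i_k$.
\end{coro}

\begin{proof}
Necessity is clear. Suppose that $\xi\notin\cH^N$. Expand $\xi$ in divided
monomials in the $y_i$, with coefficients in $\cB^N\ot\QQ$. After subtracting an
element of $\cH^N$, we may assume that no nonzero coefficient lies in $\cB^N$.
As in Theorem~\ref{thm:fp}, $\partial_iy_j=\delta_{ij}$ for $j\leq i$. If $y_i$
is the last variable that occurs and $m$ is its largest exponent, then
$\partial_i^m\xi$ is the coefficient of $y_i^{[m]}$. Repeating this step, we
reach one of the nonzero coefficients of $\xi$. It is fixed by $\kappa$ and does
not lie in $\cB^N$.
\end{proof}

\subsection{Double shuffle relations and associators}

Let $\cH^\ff_\QQ$ be the quotient of $\QQ\ot\Sh(X_1)$ by the ideal generated by
$e_0$, $e_1$ and the regularized double shuffle relations~\cite{IKZ,Rac}. Let
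$u$ be the class of $e_1e_0$ and put $\cA^\ff_\QQ=\cH^\ff_\QQ/\langle u\rangle$.
We use three known facts.
\begin{enumerate}
\item[(a)] The coproduct $\Delta_\circ$ induces a Hopf algebra structure on
$\cA^\ff_\QQ$ and a coaction on $\cH^\ff_\QQ$. The ring of coinvariants is the
polynomial ring $\QQ[u]$. This follows from Racinet's torsor theorem~\cite{Rac}.
\item[(b)] The class of $(e_1e_0)^m$ is a rational multiple of $u^m$. Indeed,
Euler's evaluation of $\zeta(2k)$ follows from the double shuffle
relations~\cite{IKZ,GKZ}, and the product of weight $1$ expresses
$\zeta(2,\dots,2)$ as a polynomial in the $\zeta(2k)$.
\item[(c)] A group-like solution $\Phi$ of Drinfeld's pentagon equation
satisfies the regularized double shuffle relations~\cite{Fu2}. If its
coefficient of $e_0e_1$ is $\mu^2/24$, it also satisfies the hexagon equations
with parameter $\mu$~\cite{Fu1}. The series
$\Phi^{\mathfrak m}=\sum_w\Imot(w)\,\overline w$, where $\overline w$ is $w$
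reversed, solves the pentagon equation~\cite[Chapter~25]{AnY}.
\end{enumerate}
Let $\cH^\ff$ and $\cA^\ff$ be the images of $\Sh(X_1)$ in $\cH^\ff_\QQ$ and
$\cA^\ff_\QQ$. By (c) there is a surjection $\cH^\ff\to\cH$ sending $u$ to
$t^2/24$. We use it to identify $\QQ[u]$ with $\QQ[t^2]$.

\begin{theorem}\label{thm:formal}
We have $\cH^\ff\cap\QQ[u]=\cB$. The ring $\cA^\ff$ is a free divided power
ring, and $\cH^\ff\cong\cB\ot\cA^\ff$ as graded rings.
\end{theorem}

\begin{proof}
The map $\cH^\ff\to\cH$ shows that $\cH^\ff\cap\QQ[u]\subseteq\cB$. By (b) and
Theorem~\ref{thm:known}.(\ref{it:euler}), the intersection contains the elements
of Lemma~\ref{lem:elements}.(\ref{it:e1}). By Lemma~\ref{lem:pd} it contains
their divided powers. Cases~1 and~4 in the proof of Theorem~\ref{thm:zp} show
that these generate $\cB\ot\ZZ_p$ for every $p$. This gives the reverse
inclusion. By (a), Theorems~\ref{thm:free} and~\ref{thm:split} apply to
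$\cA^\ff$ and $\cH^\ff$, with $\rho$ the quotient map.
\end{proof}

A {\bf rational associator} is a group-like series $\Phi$ in $e_0,e_1$, with
rational coefficients, that satisfies the pentagon and hexagon equations with
$\mu=1$. Thus $\Phi=1+[e_0,e_1]/24+\cdots$. It is {\bf even} if it has no terms
of odd weight. Let $\mathrm{den}_n(\Phi)$ be the least common denominator of the
coefficients of the words of length $n$.

\begin{theorem}\label{thm:ass}
\leavevmode
\begin{enumerate}
\item\label{it:a1}
For every rational associator $\Phi$ and every even $n$, the integer $M(n)$
divides $\mathrm{den}_n(\Phi)$.
\item\label{it:a2}
There is an even rational associator $\Phi$ with $\mathrm{den}_n(\Phi)=M(n)$ for
every even $n$. It can be chosen so that its coefficients satisfy all relations
among motivic multiple zeta values.
\end{enumerate}
\end{theorem}

\begin{proof}
(\ref{it:a1}). By (c), the coefficients of $\Phi$ define a ring homomorphism
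$\cH^\ff\to\QQ$ with $u\mapsto1/24$, that is, $t^2\mapsto1$. By
Theorem~\ref{thm:formal}, $t^n/M(n)\in\cH^\ff_n$. So $1/M(n)$ is an integer
combination of the coefficients of weight $n$.

(\ref{it:a2}). Apply $\kappa:\cH\to\cB$ to the coefficients of
$\Phi^{\mathfrak m}$ and then put $t^2=1$. Both steps are ring homomorphisms. So
the resulting series $\Phi$ is group-like and satisfies all motivic relations,
including the pentagon equation. By (c) it is a rational associator. Since
$\kappa(\cH_n)=\cB_n$, its coefficients of weight $n$ vanish for odd $n$ and
generate $M(n)^{-1}\ZZ$ for even $n$.
\end{proof}

We close with what these theorems leave open. For the real numbers
$\zeta(k_1,\dots,k_r)$, they show that the $\ZZ$-span is a quotient of the
ring~\eqref{eq:main} and contains $(2\pi)^n/M(n)$ for even $n$. That this
quotient map is an isomorphism is equivalent to the period conjecture for
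multiple zeta values, which we do not address. Nor do we decide whether
$\cH^\ff\to\cH$ is injective, that is, whether the double shuffle relations
imply all motivic relations. The generators $y_i$ are obtained by lifting a basis
of a lattice, and the isomorphisms in Theorem~\ref{thm:main}.(\ref{it:m3}) are
not claimed to respect coproducts. It would be useful to have explicit
generators, and to determine the power of $2$ in $\cB^N_n$ for odd $N\geq3$.

\end{document}
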